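\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[ON ISOMORPHISMS OF FIG\`A-TALAMANCA--HERZ ALGEBRAS]
{ON ISOMETRIC ISOMORPHISMS OF FIG\`A-TALAMANCA--HERZ ALGEBRAS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Banach algebra $A_p(G)$ determines the locally
compact group $G$, describe its contractive homomorphisms, and deduce
that for $p\neq 2$ the convolution norms on $L^p(G)$ and $L^{p'}(G)$
differ whenever $G$ is noncommutative.
\end{abstract}
\maketitle

A basic question about a Banach algebra attached to a locally compact
group $G$ is whether it determines $G$. Wendel \cite{Wen} answered it
affirmatively for $L^1(G)$, and Kalton and Wood \cite{KaWo} showed that
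an isomorphism of norm close to one already suffices. For the Fourier
algebra, Walter \cite{Wal} proved that every isometric isomorphism of
$A(G)$ onto $A(H)$ comes, up to a translation, from an isomorphism or an
anti-isomorphism of the groups. The homomorphisms of $A(G)$ into the
Fourier--Stieltjes algebra $B(H)$ were described by Cohen \cite{Coh} for
commutative groups, by Ilie and Spronk \cite{IlSp} in the completely
bounded case for amenable $G$, and by Pham \cite{Pha} in the contractive
case for all groups. Kuznetsova and Roydor \cite{KuRo} extended Walter's
theorem to isomorphisms of small distortion.

The $L^p$-version of the Fourier algebra is the Fig\`a-Talamanca--Herz
algebra $A_p(G)$ (see \cite{Her71, Her73}). The noncommutative results on
$A(G)=A_2(G)$ are proved inside the von Neumann algebra dual to it, and
this tool is missing for $p\neq 2$. Gardella and Thiel \cite{GaTh2}
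recovered $G$, for $p\neq 2$, from the dual of $A_p(G)$ equipped with the
convolution product, but the adjoint of an isomorphism of the pointwise
algebras has no evident reason to respect that product. Idempotents in
this setting were studied by Runde \cite{Run2}, and homomorphisms induced
by piecewise affine maps by Ahmadpoor and Shams Yousefi \cite{AhSh}. As
far as we know, it has remained open whether the Banach algebra $A_p(G)$
determines $G$.

To decide whether anti-isomorphisms can occur, one has to face a second
problem, that of the asymmetry of convolution norms. Let $p\neq 2$ and
$1/p+1/p'=1$. Does every noncommutative group carry a convolution
operator whose norms on $L^p$ and $L^{p'}$ are different? The first
example is due to Oberlin \cite{Obe}. Herz \cite{Her76} treated finite
groups, and for Lie groups we refer to \cite{Loh, DGR}. We know of no
answer covering all groups.

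Both problems are solved below. To state the result, let $1<p,q<\infty$,
let $(\lambda(t)f)(s)=f(t^{-1}s)$, and put $\langle f,g\rangle=\int fg$
with respect to a left Haar measure $m$. We write $\lambda_p(\mu)$ for
left convolution on $L^p(G)$ by a measure or a function $\mu$. The
algebra $A_p(G)$ consists of the functions
\[
u(t)=\sum_n \langle \lambda(t)f_n,g_n\rangle ,
\qquad \sum_n \|f_n\|_p\|g_n\|_{p'}<\infty ,
\]
and $\|u\|$ is the infimum of the latter sums. By a $q$-space we mean a
quotient of a closed subspace of an $L^q$-space. Let $B_q(H)$ be the
algebra of Herz--Schur multipliers of $H$ (cf.\ \cite{Her74, Daw}), that
is, of all continuous functions $v$ on $H$ which can be written as
\begin{equation}\label{E:schur}
v(st)=\langle \xi(t),\eta(s)\rangle \qquad (s,t\in H)
\end{equation}
with bounded maps $\xi:H\to E$ and $\eta:H\to E^*$, where $E$ is a
$q$-space. The norm of $v$ is the infimum of
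$\sup_t\|\xi(t)\|\sup_s\|\eta(s)\|$. All these algebras carry the
pointwise operations.

Let $H_0$ be a subgroup of $H$. A map $\alpha$ from a coset $h_0H_0$ into
$G$ is called affine if $\alpha(h_0h)=g_0\theta(h)$ with $g_0\in G$ and a
homomorphism $\theta:H_0\to G$. It is called anti-affine if this holds
with an anti-homomorphism $\theta$. For any set $Y\subset H$, any map
$\alpha:Y\to G$ and any function $u$ on $G$, we denote by $u^\alpha$ the
function on $H$ which equals $u\circ\alpha$ on $Y$ and $0$ elsewhere.

\begin{theorem}
Let $1<p,q<\infty$. There is a number $\delta>0$, depending only on $p$
and $q$, such that the following hold for all locally compact groups $G$
and $H$.
\begin{itemize}
\item[(i)] Every nonzero homomorphism $\Phi:A_p(G)\to B_q(H)$ with
$\|\Phi\|\leq 1+\delta$ is of the form $\Phi(u)=u^\alpha$, where $\alpha$
is a continuous affine or anti-affine map from an open coset of $H$ into
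$G$. If $p\neq 2$, then $\alpha$ is affine when $(p-2)(q-2)\geq 0$ and
anti-affine when $(p-2)(q-2)\leq 0$. Conversely, if $q=p$, then every
continuous affine map on an open coset gives a contractive homomorphism.

\item[(ii)] If there is an isomorphism of $A_p(G)$ onto $A_q(H)$ of norm
at most $1+\delta$, then $G$ and $H$ are topologically isomorphic. For
nontrivial $G$, the isometric isomorphisms of $A_p(G)$ onto $A_q(H)$ are
exactly the maps
\[
\Phi(u)(h)=u(g_0\theta(h)) \qquad (h\in H,\ u\in A_p(G)),
\]
where $g_0\in G$ and either $q=p$ and $\theta:H\to G$ is a topological
isomorphism, or $q=p'$ and $\theta$ is a topological anti-isomorphism.

\item[(iii)] If $p\neq 2$, $q=p'$ and $G$ is noncommutative, then there
is a continuous function $f$ on $G$ with compact support such that
\[
\|\lambda_p(f)\|>(1+\delta)\|\lambda_{p'}(f)\|.
\]
\end{itemize}
\end{theorem}

\begin{remark}
A continuous coefficient $\langle\pi(\cdot)\xi,\eta\rangle$ of an
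isometric representation on a $q$-space satisfies \eqref{E:schur} with
$\xi(t)=\pi(t)\xi$ and $\eta(s)=\pi(s)^*\eta$. Hence $B_q(H)$ contains
contractively the algebra $A_q(H)$ (use $\ell^q(L^q(H))$), the algebra
$B(H)$ (Hilbert spaces are $q$-spaces), and Runde's $q$-analogue of
$B(H)$ from \cite{Run1}. So the description in (i) applies to
homomorphisms into each of them. For $p=q=2$ it includes the theorems of
Walter and Pham on $A(G)$ quoted above. Note that some authors
interchange $p$ and $p'$ in the definitions.
\end{remark}

Our plan is taken from the paper of Moln\'ar and Zalar \cite{MoZa} on
local automorphisms of the convolution algebras $L^p(G)$ of compact
groups. They apply the transformation to a test function adapted to two
given group elements, and find that the underlying point map sends their
product to one of the two products of their images. Scott's theorem
\cite{Sco} makes this alternative global, and the wrong case is then
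excluded by an element which is not equivalent to its transpose. (The
same alternative is reached in \cite{Wal} through Jordan isomorphisms.)
Here the test functions can give information only through their norms.
We use a character of a commutative subgroup, perturbed by a small
multiple of one of its translates.

Let $S$ be a commutative subgroup of $G$, not necessarily closed, and
regard it as a discrete group. We extend every character $\chi$ of $S$ by
zero to $G$, and put $\chi_b(t)=\chi(b^{-1}t)$ for $b,t\in G$.

\begin{lemma}\label{L:test}
The function $\chi$ is a pointwise limit of a net in the unit ball of
$A_p(G)$. If $b\notin S$ and $\varepsilon\in\mathbb R$, then
$\chi+\varepsilon\chi_b$ is a pointwise limit of a net of elements of
$A_p(G)$ of norm at most $(1+|\varepsilon|^{p'})^{1/p'}$.
\end{lemma}

\begin{proof}
We prove the second assertion. For the first one, omit the terms
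containing $b$. Let $T\subset G$ and $F\subset S$ be nonempty finite
sets. Choose a compact neighbourhood $V$ of the identity $e$ such that
the sets $cV$, for distinct $c\in TF\cup F\cup bF$, are disjoint. Put
\[
f=\sum_{s\in F}\overline{\chi(s)}\,1_{sV},\qquad
g=\sum_{s\in F}\chi(s)\,1_{sV},\qquad
u(t)=\frac{\langle\lambda(t)f,\,g+\varepsilon\lambda(b)g\rangle}
{|F|\,m(V)} .
\]
As $F\cap bF=\emptyset$, the functions $g$ and $\lambda(b)g$ have
disjoint supports. Thus $\|u\|\leq(1+|\varepsilon|^{p'})^{1/p'}$. For
$t\in T$ we have
\[
u(t)=\chi(t)\frac{|tF\cap F|}{|F|}
+\varepsilon\chi_b(t)\frac{|b^{-1}tF\cap F|}{|F|}.
\]
Commutative groups satisfy F\o lner's condition, so $F$ can be chosen to
make $|sF\cap F|/|F|$ arbitrarily close to $1$ for all
$s\in S\cap(T\cup b^{-1}T)$. Then $u$ is arbitrarily close to
$\chi+\varepsilon\chi_b$ on $T$.
\end{proof}

To exploit these norms we use uniform convexity, much as Runde
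\cite{Run2} used the geometry of the representation space to identify
idempotents of norm one. For us the exponents are what matters. Let
$1<q\leq 2$. The inequality of Ball, Carlen and Lieb \cite{BCL} states
that in every $L^q$-space
\begin{equation}\label{E:bcl}
\Big\|\frac{f+g}{2}\Big\|^2+(q-1)\Big\|\frac{f-g}{2}\Big\|^2
\leq\frac{\|f\|^2+\|g\|^2}{2},
\end{equation}
and that of Clarkson \cite{Cla} states that in every $L^{q'}$-space
\begin{equation}\label{E:clarkson}
\Big\|\frac{f+g}{2}\Big\|^{q'}+\Big\|\frac{f-g}{2}\Big\|^{q'}
\leq\frac{\|f\|^{q'}+\|g\|^{q'}}{2}.
\end{equation}
Both pass to subspaces. They also pass to quotients, as one sees by
lifting $f$ and $g$ with almost the same norms. For any exponent $q$, a
$q$-space $X/N$ is reflexive and its dual $N^\perp/X^\perp$ is a
$q'$-space. So, for $q\leq 2$, \eqref{E:bcl} holds in every $q$-space and
\eqref{E:clarkson} holds in its dual.

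Let $\mathscr K_q(M)$ denote the closure of the ball
$\{v\in B_q(H):\|v\|\leq M\}$ in the space of all functions on $H$ with
the topology of pointwise convergence.

\begin{lemma}\label{L:convex}
Let $1<q\leq 2$, $0<r\leq 1$ and $C=48(q-1)^{-1/2}$. Suppose that
$v\in\mathscr K_q(1+r)$ and $x\in H$ satisfy $v(e)=1$ and $v(x)=\zeta$,
where $|\zeta|=1$. Then for every $h\in H$
\begin{align}
|v(hx)-\zeta v(h)|&\leq Cr^{1/2},\label{E:first}\\
|v(xhx)-\zeta v(xh)-\zeta v(hx)+\zeta^2v(h)|
&\leq Cr^{1/2+1/q'}.\label{E:second}
\end{align}
\end{lemma}

\begin{proof}
Put $M=1+2r$. Let $w\in B_q(H)$ have norm at most $1+r$, and set
\[
\beta=\frac{|w(x)+\zeta w(e)|}{2M}.
\]
Since $1/M>1-2r$, we have $\beta\geq 1-2r$ as soon as $w$ is close enough
to $v$ at $e$ and $x$. It suffices to prove the two estimates, with the
same $\zeta$, for such $w$.

Write $w(st)=M\langle\xi(t),\eta(s)\rangle$, where $\xi$ and $\eta$ take
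values in the unit balls of a $q$-space and of its dual. Then
\[
w(x)+\zeta w(e)=M\langle\xi(x)+\zeta\xi(e),\eta(e)\rangle
=M\langle\xi(h^{-1}),\eta(xh)+\zeta\eta(h)\rangle .
\]
Hence both $\xi(x)+\zeta\xi(e)$ and $\eta(xh)+\zeta\eta(h)$ have norm at
least $2\beta$, and in particular $\beta\leq 1$. We have
$1-\beta^2\leq 4r$ and $1-\beta^{q'}\leq 2q'r\leq 2^{q'}r$. So
\eqref{E:bcl} and \eqref{E:clarkson} give
\[
\|\xi(x)-\zeta\xi(e)\|\leq 4(q-1)^{-1/2}r^{1/2},\qquad
\|\eta(xh)-\zeta\eta(h)\|\leq 4r^{1/q'}.
\]
For $w$, the expressions to be estimated in \eqref{E:first} and
\eqref{E:second} are
\[
M\langle\xi(x)-\zeta\xi(e),\eta(h)\rangle
\quad\text{and}\quad
M\langle\xi(x)-\zeta\xi(e),\eta(xh)-\zeta\eta(h)\rangle .
\]
As $M\leq 3$, the assertion follows.
\end{proof}

We collect the remaining facts to be used. By Herz \cite{Her71, Her73},
$A_p(G)$ is a regular Banach algebra of continuous functions whose
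Gelfand spectrum is homeomorphic to $G$ through the point evaluations.
Scott's theorem \cite[Theorem 2]{Sco} says that if a map $\alpha$ from a
group into a group satisfies
\[
\alpha(xy)\in\{\alpha(x)\alpha(y),\ \alpha(y)\alpha(x)\}
\]
for all $x,y$, then it is a homomorphism or an anti-homomorphism.

The next statements are immediate from the definitions. Left translations
are isometries of $A_p(G)$ and of $B_q(H)$. The map $u\mapsto\check u$,
where $\check u(t)=u(t^{-1})$, is an isometric isomorphism of $A_p(G)$
onto $A_{p'}(G)$, and likewise of $B_q(H)$ onto $B_{q'}(H)$. Finally, for
every finitely supported measure $\mu$ on $G$,
\begin{equation}\label{E:dual}
\|\lambda_p(\mu)\|=
\sup\Big\{\Big|\int u\,d\mu\Big| \,:\, u\in A_p(G),\ \|u\|\leq 1\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem]
Let $\Phi$ be as in (i). For each $h\in H$ the functional
$u\mapsto\Phi(u)(h)$ is either zero or the evaluation at a point
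$\alpha(h)$. Thus $\Phi(u)=u^\alpha$, where $\alpha$ is a continuous map
from a nonempty open set $Y\subset H$ into $G$, and
\begin{equation}\label{E:hyp}
u^\alpha\in\mathscr K_q(1+\delta)\qquad(u\in A_p(G),\ \|u\|\leq 1).
\end{equation}
We shall derive the algebraic properties of $Y$ and $\alpha$ from
\eqref{E:hyp} alone.

The map $h\mapsto\alpha(h)^{-1}$ satisfies \eqref{E:hyp} with $p'$ in
place of $p$, and the map $h\mapsto\alpha(h^{-1})$ on $Y^{-1}$ satisfies
it with $q'$ in place of $q$. Each of these two operations interchanges
affine and anti-affine maps. We may therefore assume that $p,q\leq 2$.
What we have to show is that $Y$ is a coset, that $\alpha$ is affine or
anti-affine, and that it is affine if $p<2$. Replacing $\alpha$ by
$h\mapsto\alpha(h_0)^{-1}\alpha(h_0h)$ with some $h_0\in Y$, we may also
assume that $e\in Y$ and $\alpha(e)=e$.

Let $C$ be the constant of Lemma~\ref{L:convex}. Fix $0<\delta\leq 1/3$
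so small that
\begin{equation}\label{E:delta1}
C(3\delta)^{1/2}<1,\qquad C(3\delta)^{1/2+1/q'}<\delta^{1/2}.
\end{equation}
If $p<2$, then $1/p'<1/2$, and we require in addition that
\begin{equation}\label{E:delta2}
C(3\delta)^{1/2}<\delta^{1/p'}.
\end{equation}
Put $\varepsilon=\delta^{1/p'}$, so that
$\delta^{1/2}\leq\varepsilon<1$. Let $\chi$ be a character of a
commutative subgroup $S$ of $G$. The map $u\mapsto u^\alpha$ preserves
pointwise convergence, and $(1+\delta)^{1+1/p'}\leq 1+3\delta$. Hence
Lemma~\ref{L:test} and \eqref{E:hyp} show that the functions
\begin{equation}\label{E:tests}
\chi^\alpha \qquad\text{and}\qquad
(\chi\pm\varepsilon\chi_b)^\alpha\quad(b\notin S)
\end{equation}
belong to $\mathscr K_q(1+3\delta)$. If $x\in Y$ and $a=\alpha(x)\in S$,
then each of them takes the value $1$ at $e$ and the value $\chi(a)$ at
$x$. So Lemma~\ref{L:convex} applies to them with $r=3\delta$ and
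$\zeta=\chi(a)$.

We express the resulting estimates in the group ring $\mathbb Z[G]$. Put
$[h]=\alpha(h)$ for $h\in Y$ and $[h]=0$ for $h\in H\setminus Y$, and
extend functions on $G$ additively to $\mathbb Z[G]$. Then
$u^\alpha(h)=u([h])$, and
\[
\chi_b(za)=\chi(a)\chi_b(z)\qquad(z\in\mathbb Z[G],\ a\in S,\ b\in G).
\]
The coefficient of $b$ in $z$ is an integer, and it equals the mean of
$\chi_b(z)$ over the compact group of all characters $\chi$ of $S$.
Therefore
\begin{equation}\label{E:integer}
\text{if $|\chi_b(z)|<1$ for all $\chi$, then $b$ has coefficient $0$
in $z$.}
\end{equation}
Observe also that $|\chi_b(z)|=|\chi(z)|$ when $b\in S$.

Let $x,y\in Y$, and write $a=\alpha(x)$, $c=\alpha(y)$. Let $S$ be any
commutative subgroup containing $a$, and let $h\in H$. Applying
\eqref{E:first} to $\chi^\alpha$ and using \eqref{E:delta1}, we get
$|\chi([hx]-[h]a)|<1$ for every character $\chi$ of $S$. By
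\eqref{E:integer}, all points of $S$ have coefficient $0$ in
$[hx]-[h]a$. For $h=x^{-1}$ the coefficient of $e$ shows that
$x^{-1}\in Y$. If $ac=ca$, we can take $h=y$ and let $S$ be generated by
$a$ and $c$. The coefficient of $ca$ then gives $[yx]=ca$. By symmetry,
\begin{equation}\label{E:commute}
[xy]=[yx]=ac\qquad\text{whenever } ac=ca.
\end{equation}

Now let $S$ be the subgroup generated by $a$, and put
\[
z=[xyx]-[xy]a-[yx]a+ca^2 .
\]
Apply \eqref{E:second} with $h=y$ to the functions \eqref{E:tests}. In
view of \eqref{E:delta1}, this yields
\[
|\chi(z)|<\varepsilon\qquad\text{and}\qquad
|\chi(z)\pm\varepsilon\chi_b(z)|<\varepsilon\quad(b\notin S).
\]
Using both signs, we see that $|\chi_b(z)|<1$ for all $b\in G$ and all
$\chi$. Thus $z=0$ by \eqref{E:integer}, that is,
\[
[xyx]+ca^2=[xy]a+[yx]a .
\]
On the left, $ca^2$ has a positive coefficient. So one of $[xy]$, $[yx]$
equals $ca$. Interchanging $x$ and $y$, we find that one of them equals
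$ac$. If $ac\neq ca$, it follows that $\{[xy],[yx]\}=\{ac,ca\}$. Together
with \eqref{E:commute}, this proves that in every case
\[
xy\in Y\qquad\text{and}\qquad
\alpha(xy)\in\{\alpha(x)\alpha(y),\ \alpha(y)\alpha(x)\}.
\]
Hence $Y$ is a subgroup, and by Scott's theorem $\alpha$ is a
homomorphism or an anti-homomorphism.

Suppose that $p<2$. Keep the same $S$, and put $z=[yx]-ca$. This time we
apply \eqref{E:first} to the functions \eqref{E:tests} and use
\eqref{E:delta2}. We obtain again $|\chi(z)|<\varepsilon$ and
$|\chi(z)\pm\varepsilon\chi_b(z)|<\varepsilon$ for $b\notin S$. As
before, $z=0$. Thus $\alpha(yx)=\alpha(y)\alpha(x)$, and $\alpha$ is a
homomorphism.

We turn to the converse in (i). After translations, $Y$ is an open
subgroup and $\alpha$ is a continuous homomorphism. Given $u\in A_p(G)$,
write $u=\langle\pi(\cdot)\xi_0,\eta_0\rangle$, where $\pi$ acts by left
translations on $E=\ell^p(L^p(G))$ and $\|\xi_0\|\|\eta_0\|$ is as close
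to $\|u\|$ as we wish. Let $R$ be a set of representatives of the left
cosets of $Y$, and let $1_k$ be the indicator function of the point
$k\in R$. Define $\xi:H\to\ell^p(R,E)$ and $\eta:H\to\ell^{p'}(R,E^*)$ by
\[
\xi(kh)=1_k\otimes\pi(\alpha(h))\xi_0,\qquad
\eta(hk^{-1})=1_k\otimes\pi(\alpha(h))^*\eta_0
\]
for $k\in R$, $h\in Y$. Then $u^\alpha(st)=\langle\xi(t),\eta(s)\rangle$
for all $s,t\in H$. Since $Y$ is open and closed, $u^\alpha$ is
continuous. Hence $u^\alpha\in B_p(H)$ and $\|u^\alpha\|\leq\|u\|$. This
proves (i).

Next, let $\Phi$ be an isomorphism of $A_p(G)$ onto $A_q(H)$ of norm at
most $1+\delta$. It induces a homeomorphism of the spectra, so $Y=H$ and
$\alpha$ is a homeomorphism onto $G$. By (i), $\alpha(h)=g_0\theta(h)$
with a topological isomorphism or anti-isomorphism $\theta$. In the
second case $h\mapsto\theta(h)^{-1}$ is a topological isomorphism, so the
first assertion of (ii) holds.

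Assume that $\Phi$ is isometric and $G$ is nontrivial. We claim that
$q\in\{p,p'\}$. (For algebras of convolution operators the corresponding
fact is known, see \cite{GaTh1}.) Pick $x\neq e$ in $H$. The element
$a=\theta(x)$ has the same order as $x$, and by \eqref{E:dual}
\begin{equation}\label{E:poly}
\|P(\lambda_p(a))\|=\|P(\lambda_q(x))\|
\end{equation}
for every polynomial $P$, where group elements are identified with point
masses. We choose $P(\omega)=\sum_{k=0}^{n-1}c_k\omega^k$ with $|c_k|=1$
in the following way. If $a$ has finite order, let $n$ be this order,
$c_k=\exp(\pi ik(k+n)/n)$ and $\kappa=1$. The sequence $(c_k)$ is
$n$-periodic and orthogonal to its nontrivial cyclic shifts, so
$|P|=\sqrt n$ at the $n$th roots of unity. If $a$ has infinite order, let
$n$ be any power of $2$ and $\kappa=\sqrt2$, and take the Rudin--Shapiro
polynomial \cite{Rud}, for which $|P|\leq\sqrt{2n}$ on the unit circle.

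In both cases $P(\lambda(a))$ has norm at most $n$ on $L^1(G)$ and at
most $\kappa\sqrt n$ on $L^2(G)$. With $p_0=\min\{p,p'\}$ we obtain
\[
n^{1/p_0}\leq\|P(\lambda_p(a))\|\leq\kappa n^{1/p_0}.
\]
Indeed, for $p\leq 2$ the upper bound follows from the Riesz--Thorin
theorem, and the lower one by applying the operator to the indicator
function of a small neighbourhood of $e$. For $p>2$ we pass to the
adjoint $P(\lambda_{p'}(a^{-1}))$. The same bounds hold for $x$ and
$q_0=\min\{q,q'\}$. Now \eqref{E:poly} gives $p_0=q_0$, directly in the
first case and by letting $n\to\infty$ in the second. This proves the
claim.

If $p=2$, then $q=p=p'$, and $\Phi$ has the form stated in (ii). If
$p\neq 2$, then (i) shows that $\theta$ is an isomorphism for $q=p$ and
an anti-isomorphism for $q=p'$. Conversely, the maps listed in (ii) are
isometric isomorphisms. This follows from the properties of translations
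and of $u\mapsto\check u$ noted above, because a topological isomorphism
carries a Haar measure to a Haar measure.

It remains to prove (iii). Let $p\neq 2$, $q=p'$, and suppose that
\[
\|\lambda_p(f)\|\leq(1+\delta)\|\lambda_{p'}(f)\|
\]
for all continuous $f$ with compact support. Let $\mu$ be a finitely
supported measure, and let $(f_i)$ be a net of nonnegative continuous
functions of integral $1$ whose compact supports shrink to $e$. Then
$\lambda_p(\mu*f_i)\to\lambda_p(\mu)$ strongly, while
$\|\lambda_{p'}(\mu*f_i)\|\leq\|\lambda_{p'}(\mu)\|$. Therefore
\[
\|\lambda_p(\mu)\|\leq(1+\delta)\|\lambda_{p'}(\mu)\|.
\]
The finitely supported measures are precisely the linear functionals
which are continuous for pointwise convergence. By \eqref{E:dual} and the
bipolar theorem, the unit ball of $A_p(G)$ lies in the pointwise closure
of the ball of radius $1+\delta$ of $A_{p'}(G)$. Thus the identity map of
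$G$ satisfies \eqref{E:hyp} with $H=G$ and $q=p'$. Since
$(p-2)(p'-2)<0$, the first part of the proof shows that the identity map
is anti-affine. This means that $G$ is commutative.
\end{proof}

\begin{remark}
A few words are in order on the hypotheses and the scope of the theorem.

Some bound on the norm is necessary, and it cannot be independent of the
exponents. On a group of order $n$ we have
$u(t)=\langle\lambda(t)1_{\{e\}},u\rangle$ for the counting measure,
whence $\|u\|_\infty\leq\|u\|_{A_p}\leq n^{1/p'}\|u\|_\infty$. So any
bijection between the two groups of order $4$ induces an isomorphism of
their algebras $A_p$ of norm at most $4^{1/p'}$, and this tends to $1$ as
$p\to 1$. We have made no attempt to find the best $\delta$. The
restriction $p\neq 2$ in the second sentence of (i) is also needed, since
both $u\mapsto u$ and $u\mapsto\check u$ map $A(G)$ contractively into
$B_q(G)$ for every $q$.

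The group is determined by the larger algebras as well. Let $\mathscr A$
be a normed algebra of functions with contractive inclusions
$A_p(G)\subset\mathscr A\subset B_p(G)$ in which $A_p(G)$ is an ideal.
Examples are Runde's algebra \cite{Run1} and the algebra of
$p$-completely bounded multipliers \cite{Daw}. Let $\mathscr B$ be such
an algebra for $H$ and $q$, and let $\Psi:\mathscr A\to\mathscr B$ be an
isometric isomorphism. By (i), the restrictions of $\Psi$ to $A_p(G)$ and
of $\Psi^{-1}$ to $A_q(H)$ come from continuous affine or anti-affine
maps $\alpha:Y\to G$ and $\gamma:Z\to H$ on open cosets. The equality
$\Psi(v)\Psi(u)=\Psi(vu)$ for $u\in A_p(G)$ shows that
$\Psi(v)=v\circ\alpha$ on $Y$ for all $v\in\mathscr A$. Taking
$v=\Psi^{-1}(w)=w^\gamma$ with $w\in A_q(H)$, we get $\alpha(Y)\subset Z$
and $\gamma(\alpha(h))=h$ on $Y$. Since $\Psi$ is injective and $A_p(G)$
is regular, $\alpha(Y)$ is dense in $G$. The open coset $Z$ is closed, so
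$Z=G$. By symmetry $Y=H$ and $\gamma=\alpha^{-1}$. Hence $G$ and $H$ are
topologically isomorphic.

Finally, (iii) is a statement about norms. It does not assert that
$A_p(G)$ and $A_{p'}(G)$ are different sets, which is false for finite
groups. We do not determine here for which groups these two sets differ.
\end{remark}

\end{document}
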